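# The genus expansion of Weil–Petersson volumes is resurgent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the all-genus generating series of Weil–Petersson volumes, which is the perturbation series of Jackiw–Teitelboim gravity, is resurgent. For any number of boundaries of any lengths, its Borel transform continues analytically along every path avoiding $(4\pi^2)^{-1}\mathbb Z$. The series is also Borel summable in every non-real direction. Finally, we determine the large genus asymptotics of $V_{g,n}(L)$ to all orders, uniformly in all boundary lengths. For $n=1$ the leading term was conjectured by Saad, Shenker and Stanford.

## 1. Introduction

Let $V_{g,n}(L)$ be the Weil–Petersson volume of the moduli space of genus $g$ hyperbolic surfaces with geodesic boundaries of lengths $L_1,\dots,L_n$. By Mirzakhani [M],

$$V_{g,n}(L)=\sum_{d}\langle d\rangle_g\prod_{i}\frac{L_i^{2d_i}}{(2d_i+1)!},\qquad \langle d\rangle_g=\prod_i(2d_i+1)!!\int_{\overline{\mathcal M}_{g,n}}e^{2\pi^2\kappa_1}\psi_1^{d_1}\cdots\psi_n^{d_n}.$$

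Liu and Xu [LX1] showed that Mirzakhani's recursion is equivalent to the Witten–Kontsevich theorem. They asked whether the volumes obey a closed recursion in the genus, like the Painlevé I recursion for $\langle\tau_2^{3g-3}\rangle_g$. Such an equation is the usual way to gain analytic control of a divergent series. We obtain that control without one. Consider the series and its Borel transform

$$\mathcal V_n=\sum_{g:\,2g-2+n>0}V_{g,n}(L)\,\hbar^{2g-2+n},\qquad \widehat{\mathcal V}_n(s)=\sum_{g:\,2g-2+n>0} V_{g,n}(L)\frac{s^{2g-3+n}}{(2g-3+n)!}.$$

In general a hat denotes the substitution $\hbar^k\mapsto s^{k-1}/(k-1)!$, with the constant term dropped. Put

$$A=\frac1{4\pi^2},\qquad \Omega=A\mathbb Z,\qquad \xi(z)=\frac{\sin 2\pi z-2\pi z\cos 2\pi z}{4\pi^3}.$$

### Results

**Theorem A (resurgence).** Let $n\ge0$ and $L\in\mathbb C^n$. Then $\widehat{\mathcal V}_n$ converges for $|s|<A$. It continues analytically along every path in $\mathbb C\setminus\Omega$ that starts in this disc.

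**Theorem B (Borel summability).** Let $n\ge0$, $L\in\mathbb C^n$ and $0<\varepsilon<1$. There is a constant $C$ such that the continuation along rays satisfies $|\widehat{\mathcal V}_n(s)|\le Ce^{C|s|}$ whenever $|\operatorname{Im}s|\ge\varepsilon|s|$.

Thus, for small $\hbar>0$, the sum over all genera has two canonical lateral Borel sums.

For the third theorem, introduce variables $T_0,T_1,\dots$ and write $\partial_d=\partial/\partial T_d$. Summing over stable $(g,n)$ with $n\ge1$, set

$$\log Z(T)=\sum_{g,n}\frac{\hbar^{2g-2+n}}{n!}\sum_d\langle d\rangle_gT_{d_1}\cdots T_{d_n},\qquad \vartheta(z)=\sum_dT_dz^{2d+1},\qquad [z]=\Big(\frac{z^{-2d-1}}{2d+1}\Big)_{d\ge0},$$

$$S_d(z)=\sum_{j\ge0}S_{d,j}(z)\hbar^j=\partial_{d_1}\cdots\partial_{d_n}\Big(e^{2\vartheta(z)}\frac{Z(T-2[z])}{Z(T)}\Big)\Big|_{T=0}.$$

Each $S_{d,j}$ is a Laurent polynomial computed from finitely many volumes, and $S_{d,0}=2^nz^{2|d|+n}$.

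**Theorem C (uniform asymptotics).** Fix $n,p\ge1$ and put $k=2g-2+n$. As $g\to\infty$, uniformly over all $d$ with $|d|\le 3g-3+n$,

$$\langle d\rangle_g=\frac{1+O(g^{-p})}{4\pi}\sum_{j<p}\Gamma(k-j)\operatorname*{Res}_{z=0}\frac{S_{d,j}(z)}{\xi(z)^{k-j}}\frac{dz}{z}.$$

In particular, uniformly over all $L\in[0,\infty)^n$,

$$V_{g,n}(L)=\big(1+O(g^{-1})\big)\frac{\Gamma(k)}{4\pi}\operatorname*{Res}_{z=0}\ \prod_{i=1}^n\frac{2\sinh L_iz}{L_i}\ \frac{dz}{z\,\xi(z)^k}.\tag{1}$$

We do not compute the discontinuities of $\widehat{\mathcal V}_n$ at the points of $\Omega$, and Theorem C is not uniform in $n$.

### Previous work

Mirzakhani and Zograf [MZ] found the large genus expansion of $V_{g,n}(0)$ up to a constant. Their result gives the radius of convergence $A$ at $L=0$. The constant was recently determined by Wang et al. [W+], whose expansion is uniform in the number of cusps, and by Liu and Xu [LX2].

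Resurgence of $\mathcal V_n$ is assumed by Saad, Shenker and Stanford [SSS, §5.6]. It is also assumed, and tested numerically, by Eynard, Garcia-Failde, Gregori, Lewański and Schiappa [EGGLS, §6.1]. Rigorous results for topological recursion include factorial upper bounds [BEG] and Borel summability for curves attached to the Painlevé equations [P]. I know of no earlier proof of Theorem A or B.

Formula (1) for $n=1$ is the prediction of [SSS, §5.6]; see also [SW, Appendix E]. The two ends of its range were known:

- lengths $o(\sqrt g)$ [MZ, AM, W+];
- the top-degree coefficients, which are pure $\psi$ integrals [A, EGGGL, GYZ].

Between these ends, the best result I know is in [W+]. It gives the ratios of adjacent coefficients of $V_{g,1}$ with relative error $O(g^{-1/8})$.

### Method

We turn the KdV description of [MS, LX1] into a matrix factorization problem. This is a formal version of Airy parametrix matching [DKMVZ]. The determinantal formulas of [BDY] then express $\mathcal V_n$ as a sum of $m$-fold Cauchy integrals.

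We continue their Borel transforms by deforming the integration chains, an idea taken from Sauzin's work on convolution products [Sa]. Here the singularities move with the integration variables and can cancel in pairs. The new step is to construct the deformation by optimal transport duality. This keeps the chains away from all singularities, uniformly in $m$.

Theorem C uses a normed version of the calculus of factorially divergent series [Bo]. Determinantal formulas and Airy asymptotics were combined for pure $\psi$ integrals in [EGGGL].

## 2. A factorization formula for the volumes

Write $x=z^2$ and

$$N=\begin{pmatrix}1&1\\z&-z\end{pmatrix},\quad H=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad e_{12}=\begin{pmatrix}0&1\\0&0\end{pmatrix},\quad \Lambda=zNHN^{-1}=\begin{pmatrix}0&1\\x&0\end{pmatrix}.$$

For a Laurent series, $[\,\cdot\,]_-$ and $[\,\cdot\,]_+$ denote the parts with negative and nonnegative exponents. The two Airy series are

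$$a(u)=\sum_{k\ge0}\frac{(\frac16)_k(\frac56)_k}{k!}(-u)^k,\qquad b(u)=\sum_{k\ge0}\frac{(-\frac16)_k(\frac76)_k}{k!}(-u)^k.$$

With $\xi_0=2z^3/3$, the series $\Phi(x)=x^{-1/4}e^{-\xi_0/2}a(1/\xi_0)$ satisfies $\Phi''=x\Phi/4$ and $-2\Phi'=x^{1/4}e^{-\xi_0/2}b(1/\xi_0)$.

### 2.1. Input from KdV

Replace $2\pi^2$ by a variable $\lambda$, so that

$$\xi=2\sum_{j\ge0}\frac{(-\lambda)^jz^{2j+3}}{j!\,(2j+3)!!}.$$

Give $z,\hbar,\lambda,T_d$ the degrees $1,3,-2,-2d-1$. Then $Z$ and $\hbar/\xi$ are homogeneous of degree $0$.

At $\hbar=1$, the series $Z$ is, up to a constant factor, the Witten–Kontsevich tau function evaluated at $t_d=(2d+1)!!\,T_d+t_d^*$. Here $t_0^*=t_1^*=0$ and $t_d^*=-(-\lambda)^{d-1}/(d-1)!$ for $d\ge2$ ([MS]; [LX1, Theorem 3.8]). By rescaling, $Z$ is a KdV tau function for general $\hbar$. Put

$$\psi(z)=e^{\vartheta(z)}\frac{Z(T-[z])}{Z(T)},\qquad v(z)=\binom{\psi}{\partial_0\psi},\qquad \Psi(z)=\big(v(z),v(-z)\big),\qquad \nabla(x)=\sum_dx^{-d-1}\partial_d.$$

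We use four standard facts.

- **(K1)** Each $\partial_dv$ is a matrix polynomial in $x$ times $v$. This is the Lax form of the hierarchy.
- **(K2)** The differential Fay identity [AvM] holds:
$$\det(v(z),v(w))=(w-z)\,e^{\vartheta(z)+\vartheta(w)}\,Z(T-[z]-[w])/Z(T).$$
- **(K3)** $\frac12\operatorname{tr}(\Psi^{-1}\partial_z\Psi\,H)=\partial_z\vartheta+\nabla(x)\log Z$ [BDY, Theorem 1.2].
- **(K4)** At $\lambda=0$, $\hbar=1$, $T=0$ we have $v=v_0:=(a(1/\xi_0),\,zb(1/\xi_0))^t$ [KS, BDY].

Write $\Psi=GNe^{\vartheta H}$. Then $G$ is a series in $1/x$ with unipotent constant term $G(\infty)$. By (K2), $\det G=1$. Define

$$R=G(\infty)^{-1}G\big|_{T=0}=I+\sum_{k\ge1}R_k\hbar^k.$$

Each $R_k$ is a polynomial in $1/x$ without constant term. Define also

$$J=\begin{pmatrix}a(u)&a(-u)\\zb(u)&-zb(-u)\end{pmatrix}N^{-1}=\begin{pmatrix}a_{\rm even}(u)&a_{\rm odd}(u)/z\\ z\,b_{\rm odd}(u)&b_{\rm even}(u)\end{pmatrix},\qquad u=\frac{\hbar}{\xi(z)}.$$

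Then $J=I+O(\hbar)$ is even in $z$. The Airy Wronskian gives $\det J=1$.

**Lemma 1.** We have $R=EJ$, where every $\hbar$-coefficient of $E$ is holomorphic at $x=0$.

*Proof.* We must show that $GJ^{-1}$ contains no negative powers of $z$ at $T=0$. Its entries are homogeneous, so we may set $\hbar=1$ and work in $\mathbb C((1/z))[[\lambda]]$. Let $\mathcal G$ be the group of matrices over $\mathbb C[x][[\lambda]]$ congruent to $I$ modulo $\lambda$.

We have $\sum_d t_d^*z^{2d+1}/(2d+1)!!=(\xi_0-\xi)/2$. Hence $e^{(\xi_0-\xi)/2}v$ is the Witten–Kontsevich vector at $t=t^*$. By Taylor's formula, (K1) and (K4), it lies in $\mathcal Gv_0$.

Next put $\zeta=x(\xi/\xi_0)^{2/3}$. Expand $\Phi(\zeta)$ and $\Phi'(\zeta)$ in powers of $\zeta-x$, using $\Phi''=x\Phi/4$. Since $(\zeta/x)^{\pm1/4}\in1+\lambda\mathbb C[x][[\lambda]]$, we get

$$e^{(\xi_0-\xi)/2}\big(a(1/\xi),\,zb(1/\xi)\big)^t\in\mathcal Gv_0.$$

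So $v=E_1\,(a(1/\xi),zb(1/\xi))^t$ for some $E_1\in\mathcal G$. Together with the same identity at $-z$, this gives $G=E_1J$. ∎

From now on $\lambda=2\pi^2$.

### 2.2. Cyclic sums

For matrices $A_i$ attached to points $x_i=z_i^2$, and $m\ge2$, put

$$D(A_1,\dots,A_m)=-\sum\frac{\operatorname{tr}(A_{i_1}\cdots A_{i_m})}{(x_{i_1}-x_{i_2})\cdots(x_{i_m}-x_{i_1})}.$$

The sum is over the $(m-1)!$ cyclic orders. For $m=1$ put $D(A_1)=\operatorname{tr}(\Psi'\Psi^{-1}A_1)$, where the prime is $d/dx$.

Suppose $A_i=\Psi(z_i)c_i\Psi(z_i)^{-1}$. Let $\partial$ be a derivation that kills the $c_i$ and $z_i$, commutes with $d/dx$, and satisfies

$$\partial\Psi(z)=\Big(\frac{B}{x_0-x}+B_0\Big)\Psi(z)$$

with $B,B_0$ independent of $z$. Then, with $B$ attached to $x_0$,

$$\partial D(A_1,\dots,A_m)=D(B,A_1,\dots,A_m).\tag{2}$$

Indeed, $B_0$ drops out of the traces. For $m=1$, both sides equal $\operatorname{tr}(BA_1)/(x_0-x_1)^2$. For $m\ge2$, the matrix $B$ is inserted between neighbours $A_i,A_j$ with coefficient

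$$\frac1{x_0-x_j}-\frac1{x_0-x_i}=\frac{x_i-x_j}{(x_i-x_0)(x_0-x_j)},$$

which proves (2).

Put $M=z\Psi H\Psi^{-1}$, $Q=\Psi e_{12}\Psi^{-1}$ and $M_i=M(z_i)$.

**Lemma 2.** Set $T=0$ and expand in the region $|w^2|<|x_1|<\dots<|x_n|$. The coefficient of $\prod x_i^{-d_i-1}$ is

1. $\sum_g\langle d\rangle_g\hbar^{2g-2+n}$ in $D(M_1,\dots,M_n)$;
2. $-S_d(w)/(4w^2)$ in $D(Q(w),M_1,\dots,M_n)$.

*Proof.* We have $\partial_d\Psi\,\Psi^{-1}=x^dM+\partial_dG\,G^{-1}$. By (K1), this is $[x^dM]_+$ plus a matrix independent of $x$. Summing over $d$ shows that $\partial=\nabla(x_0)$ satisfies the hypothesis of (2), with $B=M(z_0)$ and $|x_0|>|x|$.

By (K3), $D(M)=\partial_z\vartheta+\nabla(x)\log Z$. Applying $\nabla(x_2),\dots,\nabla(x_n)$ gives part 1, which is the formula of [BDY]. The term $\partial_z\vartheta$ contributes no negative power of $x_1$.

By (K2),

$$D(Q(w))=\frac1{2w}\,\frac{\det(v(w),\partial_wv(w))}{\det(v(w),v(-w))}=-\frac{e^{2\vartheta(w)}}{4w^2}\frac{Z(T-2[w])}{Z(T)}.$$

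Applying $\nabla(x_1),\dots,\nabla(x_n)$ gives part 2. ∎

From now on $T=0$. Multiplying $\Psi$ on the left by a matrix independent of $z$ does not change $D$, so we take $\Psi=RN$. Then

$$M=R\Lambda R^{-1},\qquad Q=RQ_0R^{-1},\qquad D(M)=\operatorname{tr}(R'\Lambda R^{-1}),$$

where $Q_0=Ne_{12}N^{-1}$. Note that $R^{-1}=\operatorname{adj}R$ is linear in $R$.

As a check, $R_1=[J_1]_-$ gives $D(M)=\hbar\big(\frac1{8x^2}+\frac{\pi^2}{12x}\big)+\cdots$. This is $V_{1,1}=(L^2+4\pi^2)/48$.

## 3. Expansion in Cauchy integrals

### 3.1. The map $\xi$

We have $\xi'(z)=z\sin(2\pi z)/\pi$. The critical values $\xi(\ell/2)=(-1)^{\ell+1}\ell A$ therefore lie in $\Omega$.

On the boundary of the square $|\operatorname{Re}z|,|\operatorname{Im}z|\le\ell/2$ we have $|\cos2\pi z|\ge1$ and $|\tan 2\pi z|\le2$. So $|\xi|\to\infty$ uniformly on these boundaries as $\ell\to\infty$. Every component of the preimage of a disc is thus bounded, and maps properly onto that disc. Hence

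$$\xi:\ X:=\mathbb C\setminus\xi^{-1}(\Omega)\longrightarrow\mathbb C\setminus\Omega$$

is a covering map.

Let $\mathcal P=\mathbb C\setminus\{u\in\mathbb R:|u|\ge A\}$, and let $\widetilde{\mathcal P}$ be the component of $\xi^{-1}(\mathcal P)$ containing $0$. A small loop about $0$ generates $\pi_1(\mathcal P\setminus0)=\mathbb Z$, and its lift near $z=0$ closes after three turns. So $\xi^{1/3}$ is an odd conformal map from $\widetilde{\mathcal P}$ onto $\{\eta:\eta^3\in\mathcal P\}$. In particular, $0$ is the only zero of $\xi$ in $\widetilde{\mathcal P}$.

Take $n+2$ disjoint, nested, piecewise smooth Jordan curves around $0$ in $\mathcal P$, each symmetric under $u\mapsto-u$. Their preimages $\Gamma_1,\dots,\Gamma_{n+2}$ in $\widetilde{\mathcal P}$, numbered from the inside, form a *contour system*.

### 3.2. The expansion

Call a series *elementary* if it is $O(\hbar)$ and is a finite linear combination of $1$, $a(\pm\hbar/\xi)$ and $b(\pm\hbar/\xi)$, with coefficients $c(z,\hbar)$ holomorphic near $X\times\{0\}$.

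**Lemma 3.** Let $n\ge1$, and let $\nu\ge0$ be any integer. There are a finite set $\mathcal F$ of elementary series and a constant $C$ such that, for every contour system,

$$\hbar^n\mathcal V_n=\sum_{m\ge n}\hbar^{\nu(m-n)}\sum_\alpha I_{m,\alpha}.\tag{3}$$

The inner sum has at most $C^m$ terms, each of the form

$$I=\oint\!\cdots\!\oint\frac{\prod_{i=1}^mf_i(z_i,\hbar)\,dz_i}{\prod_{(i,j)\in\mathcal E}(z_i^2-z_j^2)},\qquad f_i\in\mathcal F.\tag{4}$$

Each $z_i$ runs over one of the contours. The list $\mathcal E$ has at most $m$ pairs, and the two variables in each pair lie on different contours.

*Proof.* Let $R^{(\nu)}$ and $E^{(\nu)}$ be the truncations of $R$ and $E$ modulo $\hbar^{\nu+1}$. Put

$$\tilde R=R(R^{(\nu)})^{-1},\qquad\tilde E=E(E^{(\nu)})^{-1},\qquad\tilde J=E^{(\nu)}J(R^{(\nu)})^{-1}.$$

Then $\tilde R=\tilde E\tilde J$. Moreover $\tilde J=I+\hbar^\nu U_1$ and $\tilde J^{-1}=I+\hbar^\nu U_2$, where $U_1$ and $U_2$ have elementary entries. Taking polar and regular parts gives

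$$\tilde R=I+\hbar^\nu[\tilde EU_1]_-,\qquad \tilde E=I+\hbar^\nu[\tilde RU_2]_+.$$

For $z$ outside $\Gamma_1$ and $w$ inside $\Gamma_2$ respectively, these read

$$\tilde R(z)=I+\frac{\hbar^\nu}{2\pi i}\oint_{\Gamma_1}\frac{(\tilde EU_1)(w)\,w\,dw}{z^2-w^2},\qquad \tilde E(w)=I+\frac{\hbar^\nu}{2\pi i}\oint_{\Gamma_2}\frac{(\tilde RU_2)(z)\,z\,dz}{z^2-w^2}.$$

Iteration expresses $\tilde R$ as a sum of integrals over strings of *internal* variables. These lie alternately on $\Gamma_1$ and $\Gamma_2$.

By Lemma 2,

$$\mathcal V_n=\oint_{\Gamma_3}\!\cdots\oint_{\Gamma_{n+2}}D(M_1,\dots,M_n)\prod_{i=1}^n\frac{\sinh L_iz_i}{L_i}\frac{dz_i}{2\pi i}.\tag{5}$$

Call these $n$ variables *external*. Substitute $R=\tilde RR^{(\nu)}$ and $R^{-1}=\operatorname{adj}R$, and expand in matrix entries. Each external variable carries two strings, and we give it one of the $n$ factors of $\hbar$.

Each internal variable contributes one denominator, linking it to its predecessor in the string. There are at most $n$ further denominators. They come from $D$, or from the derivative $R'$ when $n=1$. For $m$ variables in total, there are at most $C^m$ choices of cyclic order, string lengths and matrix indices. ∎

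The freedom to take $\nu$ large will be essential in §4.

**The case $n=0$.** For $g\ge2$ we have $\partial_LV_{g,1}(2\pi i)=2\pi i(2g-2)V_{g,0}$ [DN]. Take $n=1$ in (5) and replace $\sinh(Lz)/L$ by $\xi(z)/2$. The resulting series is $\mathcal W=\hbar/24+\hbar^2\partial_\hbar\mathcal V_0$, so

$$\widehat{\mathcal V}_0(s)=\big(\widehat{\mathcal W}(s)-\tfrac1{24}\big)/s.$$

The proofs of Theorems A and B for $n=1$ apply unchanged to $\mathcal W$. We therefore assume $n\ge1$.

**Lemma 4.** If $f$ is elementary, then $\hat f(z,\sigma)$ is holomorphic on $\{z\in X,\ |\sigma|<|\xi(z)|\}$. It continues along every path in $X\times\mathbb C$ starting there on which $\sigma/\xi(z)$ either avoids $\{0,1,-1\}$ or vanishes identically.

*Proof.* The Borel transforms $\hat a(t)$ and $\hat b(t)$ are $\frac{d}{dt}\,{}_2F_1(\beta,1-\beta;1;-t)$ with $\beta=\pm\frac16$. They continue along all paths avoiding $0$ and $-1$.

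If $c$ is holomorphic near $X\times\{0\}$, then $\hat c$ is holomorphic on $X\times\mathbb C$. The Borel transform of $c\cdot a(\hbar/\xi)$ is

$$\hat c(z,\sigma)+\frac{c(z,0)}{\xi}\,\hat a(\sigma/\xi)+\int_0^{\sigma/\xi}\hat c(z,\sigma-\xi t)\,\hat a(t)\,dt.$$

It is continued by integrating along the path traced by $\sigma/\xi$. The other three cases are identical. ∎

The Borel transform turns products into convolutions. Let $\Delta=\{t\in\mathbb R_{\ge0}^m:\sum t_i=1\}$. For small $s$, the integral (4) has Borel transform

$$\hat I(s)=\oint\!\cdots\!\oint\int_{\sigma\in s\Delta}\omega,\qquad \omega=\frac{\prod_i\hat f_i(z_i,\sigma_i)}{\prod_{\mathcal E}(z_i^2-z_j^2)}\,dz_1\cdots dz_m\,d\sigma_1\cdots d\sigma_{m-1}.\tag{6}$$

## 4. Proof of Theorem A

### 4.1. A transport lemma

Write $|u|_\Omega=\operatorname{dist}(u,\Omega)$. This function is even and subadditive, because $\Omega$ is a group.

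Let $\mathcal L$ be the set of odd $1$-Lipschitz functions $\varphi:\mathbb C\to\mathbb R$ that vanish on $\Omega$. It is convex, and compact for locally uniform convergence.

**Lemma 5.** For every $\sigma\in\mathbb C^m$ there is $\varphi\in\mathcal L$ with $\sum_i\varphi(\sigma_i)\ge\frac12\big|\sum_i\sigma_i\big|_\Omega$.

*Proof.* Consider the pseudometric $\varrho(u,u')=\min(|u-u'|,\ |u|_\Omega+|u'|_\Omega)$. Apply Kantorovich–Rubinstein duality to unit masses at the points $\sigma_i$ and at the points $-\sigma_i$. By Birkhoff's theorem, an optimal coupling is given by a permutation $\tau$. So there is a function $\chi$, $1$-Lipschitz for $\varrho$, with

$$\sum_i\big(\chi(\sigma_i)-\chi(-\sigma_i)\big)=\sum_i\varrho(\sigma_i,-\sigma_{\tau(i)}).$$

The function $\chi$ is constant on $\Omega$, so $\varphi(u)=\frac12(\chi(u)-\chi(-u))$ lies in $\mathcal L$. It remains to show that the right side is at least $|\sum\sigma_i|_\Omega$. By subadditivity, it suffices to treat one cycle of $\tau$.

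If every link of the cycle costs $|\sigma_i+\sigma_{\tau(i)}|$, the total cost is at least $2|\sum\sigma_i|$.

Otherwise, cut the cycle at all the other links. Each of them costs $|\sigma_i|_\Omega+|\sigma_{\tau(i)}|_\Omega$. A resulting piece, relabelled $\sigma_1,\dots,\sigma_l$, accounts for the cost

$$|\sigma_1|_\Omega+\sum_{i<l}|\sigma_i+\sigma_{i+1}|+|\sigma_l|_\Omega.$$

This is at least $|\sigma_1+\dots+\sigma_l|_\Omega$: group the $\sigma_i$ in consecutive pairs, with $\sigma_l$ left over if $l$ is odd. Summing over the pieces finishes the proof. ∎

**Lemma 6.** For $\delta>0$ and $m\ge1$ there is a map $\sigma\mapsto\varphi_\sigma$ from $\mathbb C^m$ to $\mathcal L$ such that

$$W(\sigma):=\sum_i\varphi_\sigma(\sigma_i)\ge\frac\delta4\quad\text{whenever }\Big|\sum_i\sigma_i\Big|_\Omega\ge\delta,$$

and

$$|\varphi_\sigma(u)-\varphi_{\sigma'}(u)|\le36m^2\delta^{-1}|u|\,\|\sigma-\sigma'\|_\infty.$$

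*Proof.* Take the cubical grid of mesh $\delta/(9m)$ in $\mathbb R^{2m}$. Let $(\chi_y)$ be its partition of unity by products of piecewise linear hat functions. For each grid point $y$, choose $\varphi^y$ by Lemma 5. Put $\varphi_\sigma=\sum_y\chi_y(\sigma)\varphi^y$.

If $\chi_y(\sigma)\ne0$, then $\sum|\sigma_i-y_i|\le\delta/6$. When $|\sum\sigma_i|_\Omega\ge\delta$, this gives

$$\sum_i\varphi^y(\sigma_i)\ge\tfrac12\big(\delta-\tfrac\delta6\big)-\tfrac\delta6=\tfrac\delta4.$$

The second claim follows from $|\varphi^y(u)|\le|u|$ and $\sum_y|\chi_y(\sigma)-\chi_y(\sigma')|\le36m^2\delta^{-1}\|\sigma-\sigma'\|_\infty$. ∎

### 4.2. Continuing one integral

Fix $0<\rho_0<\rho_1<\dots<\rho_{n+2}<A$, and let $\Gamma_j$ lie over the circle $|u|=\rho_j$. Then (6) is valid for $|s|\le\rho_0$, and $|\hat I|\le C^m$ there.

Let $\gamma$ be a path in $\mathbb C\setminus\Omega$ starting at a point $s_0$ with $|s_0|\le\rho_0/2$. Put $\delta=\operatorname{dist}(\gamma,\Omega)$. Subdivide $\gamma$ at points $s_0,\dots,s_K$ so that the arc from $s_k$ to $s_{k+1}$ lies in the disc $B_k=\{|s-s_k|<\delta/8\}$.

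**Proposition 7.** The function $\hat I$ continues analytically along $B_0,\dots,B_K$, and on these discs

$$|\hat I|\le C^m\,m^{(6K+8)m}.$$

The constant $C$ depends on $\mathcal F$, the contours and the subdivided path. It does not depend on $m$ or $I$.

*Proof.* **Step 1: moves.** A *move* is a map $h=\mathrm{id}+\mu\varphi$ with $\varphi\in\mathcal L$, $\mu\in\mathbb C$ and $|\mu|\le\frac12$. It is odd, fixes $\Omega$ pointwise, and satisfies

$$\tfrac12|u-u'|\le|h(u)-h(u')|\le\tfrac32|u-u'|.$$

A move acts on a pair $(z,\sigma)\in X\times\mathbb C$ as follows. Carry both $\xi(z)$ and $\sigma$ along $\mathrm{id}+t\mu\varphi$ for $0\le t\le1$, and lift the path of $\xi(z)$ to $X$.

Each map $\mathrm{id}+t\mu\varphi$ is injective, odd, and fixes $\Omega$. So each of the conditions

$$\xi\notin\Omega,\qquad \sigma\ne\pm\xi,\qquad \sigma\neq0,\qquad \sigma=0$$

is preserved.

Start with $z\in\bigcup\Gamma_j$ and $|\sigma|\le\rho_0$, and apply any $K+1$ moves. By Lemma 4, each $\hat f$ with $f\in\mathcal F$ continues along the resulting path.

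The starting point and the moves range over a compact set. The endpoint and the continued value of $\hat f$ depend continuously on them. Hence the endpoints lie in a fixed compact subset of $X\times\mathbb C$, and the continued values satisfy

$$|\hat f|\le C.\tag{7}$$

Now suppose that $z$ and $z'$ start on different contours $\Gamma_j,\Gamma_{j'}$ and undergo the same moves. Since moves are odd, at the end we have $|\xi(z)\pm\xi(z')|\ge2^{-K-1}|\rho_j-\rho_{j'}|$. The function $\xi^2$ is entire in $z^2$, so

$$|z^2-z'^2|\ge1/C.\tag{8}$$

Nothing in this step involves $m$.

**Step 2: chains.** Let $\Pi$ be the product of $\Delta$ and the $m$ contours of $I$. Define $c_0:\Pi\to X^m\times\mathbb C^m$ by $c_0(z,t)=(z,s_0t)$.

Suppose $c_k$ has been defined, with image in $\{\sum\sigma_i=s_k\}$. Let $s\in B_k$. At each point $(z,\sigma)$ of $c_k$, apply to all $m$ pairs $(z_i,\sigma_i)$ the single map

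$$h_{\sigma,s}=\mathrm{id}+\frac{s-s_k}{W(\sigma)}\,\varphi_\sigma.$$

By Lemma 6 this is a move. It produces a chain $c_{k,s}$ with image in $\{\sum\sigma_i=s\}$. Set $c_{k+1}=c_{k,s_{k+1}}$.

All these chains send the face $t_i=0$ into $\{\sigma_i=0\}$. Continuation along the moves selects a continuously varying branch of $\omega$ on each chain. Put

$$I_k(s)=\int_{c_{k,s}}\omega.$$

**Step 3: the bound.** For bounded $u,u'$ and bounded $\|\sigma\|_\infty,\|\sigma'\|_\infty$, Lemma 6 gives

$$|h_{\sigma,s}(u)-h_{\sigma',s}(u')|\le\tfrac32|u-u'|+Cm^3\|\sigma-\sigma'\|_\infty.$$

Also $|\xi'|$ is bounded below on compact subsets of $X$. Hence $c_{k,s}$ is Lipschitz, with partial derivatives at most $Cm^{3K+3}$.

Its Jacobian determinant has order $2m-1$, so it is at most $(2m-1)!\,(Cm^{3K+3})^{2m-1}$. The volume of $\Pi$ is at most $C^m$. Together with (7) and (8), this gives $|I_k|\le C^mm^{(6K+8)m}$.

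**Step 4: analyticity.** In the coordinates $(\xi(z_i),\sigma_i)$, the chain $c_{k,s}$ is an affine function of $s$ with Lipschitz coefficients. So the pulled-back integrand is bounded and, at almost every point of $\Pi$, holomorphic in $s$. Thus $I_k$ is holomorphic on $B_k$.

For $s$ near $s_{k+1}$, the chains $c_{k,s}$ and $c_{k+1,s}$ are both uniformly close to $c_{k+1}$. The linear homotopy between them therefore stays within the domains of the chosen branches. It lies in $\{\sum\sigma_i=s\}$ and sends each face $t_i=0$ into $\{\sigma_i=0\}$.

On that hyperplane $\omega$ is holomorphic of top degree. So it is closed, and it restricts to zero on each $\{\sigma_i=0\}$. Stokes' theorem for Lipschitz chains gives $I_k=I_{k+1}$ near $s_{k+1}$. The same argument gives $I_0=\hat I$ near $s_0$. ∎

### 4.3. Summing the series

The exponent $6K+8$ does not depend on $\mathcal F$. We may therefore choose $\nu=6K+9$ in Lemma 3.

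Multiplication by $\hbar^l$ corresponds to $l$-fold integration from $0$ in the Borel plane. Every point of the discs $B_k$ is reached from $0$, through the initial disc and the preceding $B_j$, by a path of length at most some fixed $\ell$. So the Borel transform of the $m$-th term of (3) is bounded on these discs by

$$C^m\,m^{(\nu-1)m}\,\frac{\ell^{\,\nu(m-n)}}{(\nu(m-n))!}.$$

This is summable over $m$, because $(\nu l)!\ge(l!)^\nu$. The series of Borel transforms therefore converges uniformly on every $B_k$, and likewise on $|s|<\rho_0$.

Since $I_{m,\alpha}=O(\hbar^m)$, its sum near $0$ is the Borel transform of $\hbar^n\mathcal V_n$. Differentiating $n$ times gives the continuation of $\widehat{\mathcal V}_n$ along $\gamma$.

Finally, $\rho_0<A$ was arbitrary. Any path starting in $0<|s|<A$ can be extended backwards along a radius, so that it starts in $|s|\le\rho_0/2$. This proves Theorem A. ∎

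## 5. Proof of Theorem B

Use Lemma 3 with $\nu=0$, so that $U_1=J-I$ and $U_2=\operatorname{adj}J-I$. Fix

$$\varepsilon=\varepsilon_0>\varepsilon_1>\dots>\varepsilon_{n+3}>0,\qquad 0<\rho_0<\dots<\rho_{n+3}<A.$$

Given $s$ with $|\operatorname{Im}s|\ge\varepsilon|s|$, define nested subsets of $\mathcal P$ by

$$Y_j=\{|u|\le\rho_j\}\ \cup\ \{|u|\le(j+1)(1+|s|),\ |\operatorname{Im}u|\ge\varepsilon_j|u|\}.$$

For $1\le j\le n+2$, let $\Gamma_j$ lie over $\partial Y_j$. All constants below are independent of $s$ and $m$.

There is $c\in(0,1)$ with the following property. For $u\in\partial Y_j$, the disc of radius $c|u|$ about $u$ lies in $\operatorname{int}Y_{j+1}\setminus Y_{j-1}$. In particular, it misses the other curves $\partial Y_{j'}$ and the segment $[-s,s]\subset Y_0$.

We need three estimates on the contours.

**(i) Size of $z$.** With $w=2\pi z$, we have $2\pi\xi/\xi'=1/w-\cot w$. This is bounded outside discs of any fixed radius $r$ about the points $w=\ell\pi$, $\ell\neq0$.

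On those discs $\xi=\xi(\ell/2)(1+O(r))$, uniformly in $\ell$. For small $r$ they therefore miss the set $|\operatorname{Im}\xi|\ge\varepsilon_{n+3}|\xi|$. On that set $|dz/d\xi|\le C/|\xi|$. Integrating along rays gives

$$|z|\le C\log(2+|\xi(z)|).$$

**(ii) Denominators.** Let $z,z'$ lie on different contours. On the disc of radius $c|\xi(z)|$ about $\xi(z)$, the local branch $\xi\mapsto x$ is univalent and omits $z'^2$. Both facts hold because $x$ determines $\xi$ up to sign.

Koebe's quarter theorem gives $|z^2-z'^2|\ge\frac c4|\xi|\,|dx/d\xi|$. Hence

$$\frac{|z\,dz|}{|z^2-z'^2|}\le C\,\frac{|d\xi|}{|\xi|}.$$

Since $dx/d\xi=2\pi/\sin2\pi z$, estimate (i) also gives $|z^2-z'^2|^{-1}\le(2+|s|)^C$.

**(iii) Numerators.** For $\sigma\in[0,s]$, the ratio $\sigma/\xi$ stays at distance at least $c$ from $\pm1$. The principal branches of $\hat a(t)$ and $\hat b(t)$ are bounded away from $t=-1$, since they are $O(|t|^{-5/6})$ at infinity. So the entries of $\hat U_1$ and $\hat U_2$ are at most $C\log(2+|\xi|)/|\xi|$.

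Now estimate (6). Pair each internal variable with the denominator linking it to its predecessor. By (ii) and (iii), it contributes at most

$$C\int_{\partial Y_j}\frac{\log(2+|u|)}{|u|^2}\,|du|\le C.$$

By (i) and (ii), the $n$ external variables and the remaining denominators contribute at most $(2+|s|)^C$. The simplex contributes $|s|^{m-1}/(m-1)!$.

With these contours fixed, each integral (6) is holomorphic on a neighbourhood of $[0,s]$ that is independent of $m$. The sum converges uniformly there, because of the factor $1/(m-1)!$. It is therefore the continuation along $[0,s]$ of the Borel transform of $\hbar^n\mathcal V_n$. At $s$ it is bounded by

$$(2+|s|)^C\sum_m\frac{C^m|s|^{m-1}}{(m-1)!}\le C'e^{C'|s|}.$$

Since $\varepsilon$ was arbitrary, Cauchy's estimates give a bound of the same form for the $n$-th derivative, which is $\widehat{\mathcal V}_n$. ∎

## 6. Proof of Theorem C

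### 6.1. Positivity

The function $\xi$ is a constant multiple of $z^{3/2}J_{3/2}(2\pi z)$, where $J_{3/2}$ is the Bessel function. Hence

$$\xi=\tfrac23z^3\prod_j(1-z^2/\zeta_j^2)$$

with real $\zeta_j>\frac12$. So for $k\ge1$, the series $z^{3k}\xi^{-k}$ is a power series in $z^2$ with strictly positive coefficients. Put

$$c(k,q)=\operatorname*{Res}_{z=0}z^{q-1}\xi^{-k}dz.$$

**Lemma 8.** Let $0<q\le3k$ with $q\equiv k\pmod 2$. Then $\inf_{0<r\le1/2}r^q\xi(r)^{-k}\le Ck\,c(k,q)$, with $C$ absolute.

*Proof.* If $q=3k$, let $r\to0$. Otherwise choose $r$ with $r\xi'(r)/\xi(r)=q/k$. This is possible because the left side runs from $3$ to $0$ on $(0,\frac12]$.

The numbers

$$P_i=c(k,3k-2i)\,r^{2i-3k}\xi(r)^k,\qquad i\ge0,$$

form a probability distribution with integer mean $\mu=(3k-q)/2$. It is log-concave, being a limit of convolutions of geometric distributions.

Jensen's inequality gives $\log P_\mu\ge\sum P_i\log P_i$. A distribution on $\mathbb Z_{\ge0}$ with mean $\mu$ has entropy at most $1+\log(\mu+1)$. So $P_\mu\ge1/(e(\mu+1))$, which proves the claim. ∎

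### 6.2. A calculus of late coefficients

For $0<r\le\frac12$, put $|\sum f_lz^l|_r=\sum|f_l|r^l$ on Laurent series with finite polar part. For matrices put

$$\|F\|=|F_{11}|_r+|F_{22}|_r+r|F_{12}|_r+r^{-1}|F_{21}|_r.$$

This norm is submultiplicative, and the projections $[\,\cdot\,]_\pm$ do not increase it. With $\rho=\xi(r)$, we have

$$|\xi^{-k}|_r=\rho^{-k},\qquad \|\Lambda\|=2r,\qquad \|Q_0\|=2.$$

All constants below are independent of $r$, $k$ and $d$.

Say that $F=\sum F_k\hbar^k$ has *type $p$* if $\|F_k\|\le C\rho^{-k}$ for $k\le p$, and

$$\Big\|F_k-\sum_{j<p}\Gamma(k-j)\,F_j^\sharp(\xi^{j-k})\Big\|\le C\,\Gamma(k-p)\rho^{-k}\qquad(k>p).$$

Here the $F_j^\sharp$ are specified linear maps on scalar Laurent series, of operator norm at most $C\rho^{-j}$. Write

$$\delta_fF=\sum_jF_j^\sharp(f)\hbar^j\pmod{\hbar^p}.$$

**Lemma 9.** If $F$ and $\tilde F$ have type $p$, then so does $F\tilde F$, with

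$$\delta_f(F\tilde F)=\delta_fF\cdot\tilde F+F\cdot\delta_f\tilde F.$$

If moreover $\tilde F$ has type $p+1$ and $\tilde F_0=0$, then $F\tilde F$ has type $p+1$, with the same formula. The first statement also holds for bounded multilinear maps, with constants proportional to the norm of the map.

*Proof.* For $p\ge1$ we have

$$\sum_{i=p}^{k-p}\Gamma(i)\Gamma(k-i)=O(\Gamma(k-p)).\tag{9}$$

So in $\sum_iF_{k-i}\tilde F_i$, the terms with $p\le i\le k-p$ go into the remainder. This also holds for $p=0$.

In each other term, one factor has an index $i<p$. Expanding the other factor to order $p-i$ gives the Leibniz formula.

For the second statement, repeat the argument with $p+1$ in place of $p$. Since $\tilde F_0=0$, the expansion of $F$ is needed only to order $p$. The multilinear case follows in the same way. ∎

**Lemma 10.** The series $R$ has type $p$ for every $p$, with

$$\delta_fR\cdot R^{-1}=\frac1\pi\operatorname*{Res}_{w=0}\frac{f(w)Q(w)\,w\,dw}{x-w^2}.$$

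*Proof.* We use the classical expansion [DLMF, 5.11.19]

$$\frac{(\beta)_k(1-\beta)_k}{k!}\sim\frac{\sin\pi\beta}{\pi}\sum_{j\ge0}(-1)^j\frac{(\beta)_j(1-\beta)_j}{j!}\,\Gamma(k-j).$$

Take $\beta=\pm\frac16$. It shows that the second column of $J_kN$ has the expansion

$$\frac1{2\pi}\sum_j\Gamma(k-j)\,\xi^{j-k}\cdot(\text{first column of }J_jN).$$

The two columns are exchanged by $z\mapsto-z$. Hence $J$ has every type, with

$$\delta_fJ=\tfrac1\pi\,J\,(fQ_0)^{\rm ev},$$

where "ev" denotes the even part in $z$.

By Lemma 1,

$$E=I-[E(J-I)]_+,\qquad R=I+[E(J-I)]_-.\tag{10}$$

The numbers $e_k=\rho^k\|E_k\|$ therefore satisfy $e_0=2$ and $e_k\le C\sum_{i=1}^k\Gamma(i)e_{k-i}$. If $e_l\le B\,\Gamma(l)$ for $1\le l<k$, then (9) gives $e_k\le(2C+C'B/k)\Gamma(k)$.

Taking $B$ large enough to cover the finitely many small $k$, induction shows that $E$ has type $0$. By Lemma 9 and (10), $E$ and $R$ then have types $1,2,\dots$ in succession.

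From (10) we also get

$$\delta_fR=\delta_fE\cdot J+E\,\delta_fJ.$$

Here $\delta_fR$ has only negative powers of $x$, and $\delta_fE$ only nonnegative ones. Multiply on the right by $R^{-1}=J^{-1}E^{-1}$ and take polar parts. This gives $\delta_fR\cdot R^{-1}=\frac1\pi[(fQ)^{\rm ev}]_-$, which is the stated residue. ∎

### 6.3. Conclusion

Put $q=2|d|+n$. Then $q\le3k$ and $q\equiv k\pmod2$. By Lemmas 9 and 10, $M/r$ has every type. Its coefficients, and those of $\delta_fM$, have degree at most $1$ in $x$.

**The coefficient map.** Let $n\ge2$. Extracting the coefficient of $\prod x_i^{-d_i-1}$ from $D(A_1,\dots,A_n)$ is multilinear in the $A_i$. On series of degree at most $1$, this map has norm at most $C(1+|d|)r^{2|d|}$.

To see this, note first that monomials $x_i^{l_i}$ contribute only if $\sum l_i=-|d|$. Now expand the $n$ denominators of one cyclic term as geometric series. For given $l_i$, the $n$ summation indices are determined by one index adjacent to the largest variable $x_n$. That index is at most $d_n$.

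For $n=1$, the same bound holds for the bilinear map $(F,\tilde F)\mapsto[x^{-d-1}]\operatorname{tr}(F'\tilde F)$, on series $F$ of degree at most $0$ and $\tilde F$ of degree at most $1$. We apply it to $F=R$ and $\tilde F=\Lambda R^{-1}$.

**The expansion.** By Lemma 2(1), Lemma 9 now applies to the series $\sum_g\langle d\rangle_g\hbar^{2g-2+n}$. By Lemma 10, $\delta_f$ acts as the derivation in (2) with $x_0=w^2$ and $B=-Q(w)$, followed by $\frac1\pi\operatorname{Res}_{w=0}f(w)\,w\,dw$. Lemma 2(2) then gives

$$\delta_f\sum_g\langle d\rangle_g\hbar^{2g-2+n}=\frac1{4\pi}\operatorname*{Res}_{w=0}f(w)S_d(w)\frac{dw}{w}.$$

Thus, for every $r\in(0,\frac12]$,

$$\langle d\rangle_g=\frac1{4\pi}\sum_{j<p}\Gamma(k-j)\operatorname*{Res}_{z=0}\frac{S_{d,j}}{\xi^{k-j}}\frac{dz}z+O\big(k\,\Gamma(k-p)\,r^q\xi(r)^{-k}\big).\tag{11}$$

By Lemma 8, the error is $O(k^2\,\Gamma(k-p)\,c(k,q))$.

**Size of the terms.** The $\hbar^j$-coefficient of $Z(T-2[z])/Z(T)$ is a polynomial in $1/z$ and finitely many $T_i$. By homogeneity, $z^{-q}S_{d,j}$ is therefore a combination of the monomials $z^{2l-3j}$ with $0\le2l\le3j$. Its coefficients are bounded independently of $d$.

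So $z^{-q}S_{d,j}$ is dominated coefficientwise by $C_j\,\xi^{-j}$. The $j$-th term of (11) is thus $O(\Gamma(k-j)\,c(k,q))$. The term $j=0$ equals $\frac{2^n}{4\pi}\Gamma(k)\,c(k,q)$, which is positive.

Applying (11) with $p+2$ in place of $p$ now proves the first assertion of Theorem C.

For (1), take $p=1$, multiply by the nonnegative weights $\prod L_i^{2d_i}/(2d_i+1)!$, and sum over $d$. Terms with $q>3k$ vanish on both sides. ∎
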